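\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,geometry}
\usepackage[shortlabels]{enumitem}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\D}{\mathbb D}
\newcommand{\cL}{\mathcal L}
\newcommand{\tth}{\tilde\theta}

\title[Nowhere dense orbits and two or infinity]{Nowhere dense orbits and a two-or-infinity theorem for three-dimensional energy surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study arbitrary smooth Hamiltonians on $\R^4$. We prove that on every compact regular level set the nowhere dense orbits form a dense set. This strengthens Prasad's dense existence theorem for proper compact invariant sets. We then prove that, for almost every energy, each compact component of the level set carries either two or infinitely many closed orbits. This answers a question of Prasad. If there are two, then the component is a three-sphere, and the orbits are irrationally elliptic and form a Hopf link. No contact-type or genericity assumption is made. Degenerate orbits are handled by a local dichotomy for smooth area-preserving maps.
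\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background and statement of main results}
Let $\Omega$ be the standard symplectic form on $\R^4$. A smooth function $H$ determines a vector field $X$ by $\Omega(X,-)=-dH$, and $X$ is tangent to the level sets of $H$. On a level of contact type the flow is a reparameterized Reeb flow, and much is known about it. For general levels the closest earlier work is Prasad's article \cite{Pra24}, which treats both invariant sets and closed orbits. We strengthen its conclusions about each.

\subsubsection{Dense existence of nowhere dense orbits}
Fish and Hofer \cite{FH23} answered a question of Herman in dimension four by showing that a compact regular level $Y$ always contains a non-dense orbit. Prasad \cite[Theorem 1]{Pra24} showed that $Y$ contains infinitely many proper compact invariant sets with dense union. That conclusion leaves open the possibility that the flow is minimal on some open part of $Y$. Our first theorem excludes this.

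\begin{thm}\label{thm:dense}
Let $Y$ be a compact, connected, regular level set of a smooth function $H:\R^4\to\R$. Then every non-empty open subset of $Y$ meets an orbit whose closure has empty interior in $Y$.
\end{thm}

Finitely many nowhere dense sets cannot have dense union, so Theorem~\ref{thm:dense} contains Prasad's theorem. An equivalent statement is that the complement of a proper closed invariant set is never minimal. This property originates in work of Le Calvez and Yoccoz \cite{LCY97} on the two-sphere. Cristofaro-Gardiner and Prasad \cite{CGP24} proved it for Reeb flows with torsion Chern class. In $\R^4$ it follows from \cite[Theorem 2]{Pra24} for almost every level, whereas Theorem~\ref{thm:dense} applies to every level.

\subsubsection{Two or infinitely many closed orbits}
By Hofer--Zehnder and Struwe \cite{HZ87,Str90}, almost every compact regular level contains a closed orbit. Prasad raised the bound to two in $\R^4$. He obtained infinitely many when, on almost every level, all closed orbits are hyperbolic or Moser stable \cite[Theorems 3 and 4]{Pra24}. He asked whether almost every level has two or infinitely many \cite[\S1.3]{Pra24}. The question has to be read one component at a time, since two disjoint irrational ellipsoids carry four closed orbits.

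For Reeb flows, the dichotomy goes back to Hofer--Wysocki--Zehnder \cite{HWZ98,HWZ03}. It was proved for nondegenerate flows in \cite{CGHP19,CDR23}. Cristofaro-Gardiner--Hryniewicz--Hutchings--Liu \cite{CGHHL23b} proved it for all Reeb flows with torsion Chern class, having described the case of two orbits in \cite{CGHHL23a}. Our second theorem answers Prasad's question. A closed orbit is \emph{irrationally elliptic} if its linearized return map has eigenvalues $e^{\pm2\pi i\theta}$ with $\theta\in\R\setminus\Q$.

\begin{thm}\label{thm:two}
Let $H:\R^4\to\R$ be smooth. For almost every $s\in\R$, each compact connected component $Y$ of $H^{-1}(s)$ satisfies one of the following.
\begin{enumerate}[(a)]
\item $Y$ contains infinitely many closed orbits.
\item $Y$ is diffeomorphic to $S^3$ and contains exactly two closed orbits. They are irrationally elliptic and form a Hopf link.
\end{enumerate}
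\end{thm}

So at almost every energy, a component that is not a sphere, or that contains a hyperbolic or degenerate closed orbit, has infinitely many closed orbits. Theorem~\ref{thm:two} implies \cite[Theorems 3 and 4]{Pra24}. It also gives the dichotomy on every stable hypersurface in $\R^4$, since such a hypersurface lies in an interval of levels with equivalent flows.

\subsubsection{A local dichotomy}
The following result controls degenerate closed orbits.

\begin{thm}\label{thm:local}
Let $f$ be a smooth germ of a symplectic diffeomorphism of $(\R^2,0)$ such that the eigenvalues of $Df(0)$ are roots of unity. Then either every neighborhood of $0$ contains a periodic orbit other than $\{0\}$, or some neighborhood of $0$ contains no full orbit other than $\{0\}$.
\end{thm}

The nearest result we know is due to Yan \cite{Yan16}, who was motivated by a conjecture of Le Roux. It shows that a degenerate isolated fixed point of index one is accumulated by periodic points, for maps of finite-area surfaces that are isotopic to the identity relative to that point.

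\subsection{Comments on the proofs}
We take from \cite{Pra24} the idea of passing a degree $d$ holomorphic curve in $\mathbb{CP}^2$ through on the order of $d^2$ points in a stretched neck. The adiabatic stretching that we use comes from \cite{FH22}. Limits of curves of low action are invariant sets, as shown in \cite{FH23,CGP24} under bounds on topology. Lemma~\ref{lem:barrier} proves this by a maximum principle, with no such bounds.

\subsubsection{Nowhere dense orbits}
In \cite{FH23,Pra24} an invariant set is shown to be proper by intersecting with a piece of a holomorphic line transverse to the flow, located somewhere in $Y$. Lemma~\ref{lem:barrier} lets us place that piece inside any minimal open set.

\subsubsection{Two or infinitely many closed orbits}
Suppose that there are finitely many closed orbits. We show that most point constraints either lie on a piece of curve trapped near an isolated orbit, or use up at least $2$ units of Euler characteristic. Equality forces an annulus joining two elliptic orbits. There are about $d^2/2$ constraints and only $d^2$ units, so trapped pieces and annuli pass through every point. Positivity of intersections and connectedness of $Y$ then leave room for only one pair of orbits.

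Finding annuli by averaging Euler characteristics is modeled on \cite{CGHP19,CGHHL23b}. Our fluxes are a version of Hutchings' knot filtration \cite{Hut16}, and Lemma~\ref{lem:crossing} is a crossing energy estimate in the sense of Ginzburg--G\"urel \cite{GG18}. We use neither embedded contact homology nor a surface of section. The almost conserved energy behind Theorem~\ref{thm:local} is in the spirit of backward error analysis \cite{BG94}.

\subsection{Remarks and questions}
Theorem~\ref{thm:two} says nothing about an individual level. In particular, we do not decide whether every level has a closed orbit, or whether every level has three ergodic measures, as asked in \cite{Pra24}. It would also be interesting to prove Theorem~\ref{thm:dense} for all nonsingular exact volume-preserving flows of nonzero helicity, where no pencil of lines is available.

\subsection{Outline of article}
Section~\ref{sec:prelim} contains preliminaries and \S\ref{sec:dense} proves Theorem~\ref{thm:dense}. Section~\ref{sec:two} reduces Theorem~\ref{thm:two} to two propositions, which are proved in \S\ref{sec:annuli}. Appendix~\ref{sec:local} proves Theorem~\ref{thm:local} and is independent of the rest.

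\section{Preliminaries}\label{sec:prelim}

\subsection{Neck stretching}\label{subsec:neck}
Let $Y$ be a compact regular component of $H^{-1}(0)$. Choose a collar $I\times Y$ on which $H$ is the first coordinate $s$. After rescaling $\Omega$, we regard the collar as a subset of $\mathbb{CP}^2\setminus\D$, where $\D$ is a line of area $1$. Let $\nu$ be a primitive of $\Omega$ on $\mathbb{CP}^2\setminus\D$. On the collar put
\[\lambda=\Omega(\partial_s,-),\qquad \omega=\Omega-ds\wedge\lambda,\qquad \xi=\ker ds\cap\ker\lambda .\]
Then $\lambda(X)=1$, and the kernel of $\omega$ is the \emph{vertical plane} spanned by $\partial_s$ and $X$. Fix an $\omega$-compatible complex structure on $\xi$. Given a small $h>0$ and $K\ge1$, extend it to an $\Omega$-compatible almost-complex structure $J_K$ on $\mathbb{CP}^2$ such that $\D$ is holomorphic and $J_K\partial_s=KX$ for $|s|\le2h$.

The \emph{window} of radius $R$ about a level $\sigma$ is $(-R,R)\times Y$, with coordinate $a=K(s-\sigma)$. There $J_K\partial_a=X$, and we use the metric $(da\wedge\lambda+\omega)(-,J_K-)$. The integrals of $\Omega$, of $da\wedge\lambda+\omega$ and of $\omega$ over a holomorphic curve are its \emph{area}, \emph{stretched area} and \emph{action}. On complex lines,
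\begin{equation}\label{eq:compare}
0\le\omega\le\Omega,\qquad 0\le da\wedge\lambda+\omega\le K\Omega .
\end{equation}
A sequence of windows \emph{converges} if $\lambda$, $\omega$ and the almost-complex structures converge in $C^0$, and stay bounded in $C^1$, with limit the smooth translation-invariant data of one level. This happens when $K\to\infty$ and the centers converge in $(-2h,2h)$.

\subsection{Holomorphic curves}
Our curves have smooth, possibly disconnected domains and are non-constant on each component. Intersections of a curve with subsets of the target are taken in the domain. A \emph{slice} is the intersection with a level that is a regular value of $s$ on the curve; $\lambda$ is positive along it. A \emph{subvariety} of an open set is the image of a proper holomorphic curve without boundary. The collar contains no closed curve, because $\Omega$ is exact there. We use the following known facts.

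\begin{enumerate}[(F1)]
\item For any tame almost-complex structure on $\mathbb{CP}^2$, any $d(d+3)/2$ points lie on a closed curve of degree $d$ and total genus at most $(d-1)(d-2)/2$. See \cite{Gro85} and \cite[Appendix A]{Pra24}, and normalize the nodal curve given there. The degree one curves, called \emph{lines}, are embedded spheres. Those through a given point form a continuous family, parameterized by $S^2$, that covers $\mathbb{CP}^2$ \cite{Gro85}.
\item A proper curve through the center of a small ball of radius $r$ has area at least $cr^2$ in that ball \cite{Sik94}. For stretched area, the constants are uniform along a converging sequence of windows.
\item For $C^\infty$-convergent almost-complex structures on a four-manifold, subvarieties of bounded area subconverge, as currents and locally as sets, to a subvariety \cite[Proposition 3.3]{Tau98}. Subvarieties with no common component have isolated intersections. An isolated intersection has positive index \cite{McD91}, and so persists along converging sequences.
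\item Suppose that $\lambda$ is independent of $s$ and that windows of radius $8$ converge in $C^\infty$. There is $\delta>0$ such that the following holds far along the sequence. Let $u:\Sigma\to[-8,8]\times Y$ be a compact connected curve of action at most $\delta$, with immersed boundary lying outside $[-4,4]\times Y$. If $|a(u(z))|<2$, then the component through $z$ of the preimage of the $\delta$-ball about $u(z)$ has stretched area at most $\delta^{-1}(\chi(\Sigma)^2+1)$. This is the local area bound of \cite{CGP24}, in the form \cite[Proposition 2.4]{Pra24}. We need it only for Theorem~\ref{thm:dense}.
\end{enumerate}

\subsection{A maximum principle}
Let $Z$ be a closed subset of a window. Call $p\in Z$ \emph{exposed} if, in some chart, there is a closed Euclidean ball that meets $Z$ only at its boundary point $p$, and whose tangent hyperplane at $p$ does not contain the vertical plane.

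\begin{lem}\label{lem:barrier}
Let $C_k$ be proper curves in converging windows of radius $R$. Suppose that their images converge, locally in the Hausdorff sense, to $Z$.
\begin{enumerate}[(a)]
\item Near an exposed point of $Z$, the stretched area of $C_k$ is at most a constant times the action of $C_k$, for large $k$.
\item Let $U\subset Y$ be open and invariant. If $Z$ has no exposed point in $(-R,R)\times U$, then its part in this set is $(-R,R)\times\Lambda$ with $\Lambda$ invariant.
\item If the actions of $C_k$ tend to $0$, then $Z=(-R,R)\times\Lambda$ with $\Lambda\subset Y$ compact and invariant.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Write the ball as $\{\varrho\ge0\}$, with $\varrho=r_0^2-|x-x_0|^2$. Let $J$ be the $k$-th almost-complex structure and put $d^cu=-du\circ J$. The form $d\varrho$ does not vanish on the vertical plane at $p$. Hence near $p$, uniformly for large $k$,
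\[d\varrho(v)^2+d\varrho(Jv)^2\ge c_1|v|^2-c_2\,\omega(v,Jv),\qquad |dd^c\varrho(v,Jv)|\le c_2|v|^2 .\]
For a large constant $A$, the function $u=e^{A\varrho}$ therefore satisfies
\[dd^cu(v,Jv)\ge|v|^2-c_3\,\omega(v,Jv)\]
on a small closed ball $V$ centered at $p$. There is $\delta>0$ such that $\varrho<-\delta$ on $C_k\cap\partial V$ for large $k$. Choose a regular value $t\in(-\delta,-\delta/2)$ of $\varrho$ on $C_k$. The surface $C_k\cap V\cap\{\varrho\ge t\}$ is compact, and $u$ takes its minimum along the whole boundary. By Stokes' theorem the integral of $dd^cu$ over it is non-positive. So its stretched area is at most $c_3$ times its action.

(b) By Bony's theorem \cite{Bon69}, a closed set is invariant under a Lipschitz vector field that is tangent to every ball touching the set from outside. Apply this to $\partial_a$ and to $X$.

(c) By (a) and (F2), there is no exposed point. Apply (b).
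\end{proof}

\section{Dense existence of nowhere dense orbits}\label{sec:dense}

\begin{prop}\label{prop:minimal}
There is no non-empty open invariant set $U\subset Y$ such that every orbit in $U$ is dense in $U$.
\end{prop}

\subsection{Proof of Theorem~\ref{thm:dense}}
Suppose that every orbit through some non-empty open set is somewhere dense, and let $U_0$ be the union of these orbits. For $x\in U_0$, let $U_x$ be the intersection of $U_0$ with the interior of the orbit closure of $x$. This set is open, invariant and contains $x$. If $x'\in U_x$, then $U_{x'}\subset U_x$. So $U_{x'}$ meets the orbit of $x$, hence contains $x$, and $U_{x'}=U_x$. Thus every orbit in $U_x$ is dense in $U_x$, contrary to Proposition~\ref{prop:minimal}.\qed

\subsection{Proof of Proposition~\ref{prop:minimal}}
The orbits depend only on the hypersurface $Y$. By the coisotropic neighborhood theorem we may therefore assume that $\lambda$ is independent of $s$. Fix $h$ and suppose that $U$ exists. We let $K\to\infty$ and pass to subsequences freely.

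\medskip\noindent\textbf{Step 1: Curves of fixed degree that fill $U$.}
Fix a closed ball $U'\subset U$ and a point $x\in U'$. By Lemma~\ref{lem:barrier}(c), there is $\hbar>0$ with the following property for large $K$ and small $\sigma$. A proper curve of action less than $\hbar$ in the unit window about $\sigma$ that meets $\{0\}\times U'$ also meets $(\frac14,\frac34)\times U'$.

Fix $d$ with $2/(d+3)<\hbar$. Let $C_K$ be a curve from (F1) through the points $(jK^{-1/2},x)$, for $1\le j\le d(d+3)/2$. For some $j$, the part of $C_K$ in $|s-jK^{-1/2}|<K^{-1/2}/2$ has area less than $\hbar$. This region has stretched length $K^{1/2}$. Throughout its upper half, $C_K$ passes over $U'$ at heights less than $1$ apart. So there are levels $\sigma_K\to0$ such that $C_K$ meets $\{\sigma_K\}\times U'$ and has action tending to $0$ in the window of radius $8$ about $\sigma_K$. We work in these windows. By Lemma~\ref{lem:barrier}(c), the limit of $C_K$ contains $(-8,8)\times U$.

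\medskip\noindent\textbf{Step 2: Bounded topology.}
Choose $R\in(4,5)$ with $\pm R$ regular, and let $\Sigma$ be a component of $C_K\cap\{|a|\le R\}$. Consider a component $F$ of $C_K\setminus\Sigma$ adjacent to $\Sigma$. Call it \emph{long} if it reaches $|a|\ge7$.

A long component has area at least some $c>0$ independent of $K$. Indeed, $s$ has an extremum on $F$ at a point with $|a|\ge7$. If this point lies in $|s|\le h$, then Lemma~\ref{lem:barrier}(c) bounds from below the action of $F$ in the unit window about it. Otherwise $F$ crosses at least $hK/3$ disjoint unit windows, and we apply (F2) and \eqref{eq:compare}.

Add to $\Sigma$ the adjacent components that are not long. The resulting surface has at most $\operatorname{genus}(C_K)+d/c$ boundary circles, so its Euler characteristic is bounded. Now apply (F4) and (F3). Near any point of $(-2,2)\times U$, suitable pieces of $C_K$ converge to a subvariety through that point with zero action. Near the point, this subvariety is a disk tangent to the vertical planes.

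\medskip\noindent\textbf{Step 3: A transverse piece of a line.}
Let $V\subset(-1,1)\times U$ be a closed ball, and consider the lines through a point of $\D$. Those meeting $V$ form a closed set, which omits $\D$. Those meeting the interior of $V$ form a non-empty open set. By connectedness, some line $\ell_K$ meets $V$ but not its interior.

The limit of $\ell_K$ meets $(-1,1)\times U$ without containing it. By Lemma~\ref{lem:barrier}(b) it has an exposed point $p$ there. By Lemma~\ref{lem:barrier}(a) and (F3), the lines converge near $p$ to a subvariety through $p$. This subvariety is not everywhere vertical, since it would then enter the ball that exposes $p$. So its smooth part contains a disk $\Delta\subset(-1,1)\times U$ transverse to the vertical planes. In particular, the action of $\ell_K$ in the window is bounded below, so $\ell_K$ is not a component of $C_K$ for large $K$.

\medskip\noindent\textbf{Step 4: Counting intersections.}
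Choose $d+1$ points on $\Delta$. At each of them, the vertical disk from Step 2 meets $\Delta$ in an isolated point. By (F3), $C_K\cdot\ell_K\ge d+1$ for large $K$. This is impossible because $C_K$ has degree $d$.\qed

\section{Two or infinitely many closed orbits}\label{sec:two}

By Sard's theorem we need only consider regular values. Countably many collars cover all compact regular components of level sets, so we work in one collar $I\times Y$ with $Y$ connected. We abbreviate irrationally elliptic to \emph{irrational}, and call all other closed orbits \emph{rational}. A rational orbit is either hyperbolic or \emph{resonant}, meaning that its eigenvalues are roots of unity. We write $|S|$ for the outer measure of $S\subset\R$. \emph{Flat} means vanishing to infinite order.

\subsection{Choice of a level}

\begin{lem}\label{lem:flat}
Let $F(s,w)$ be a smooth map from an open subset of $\R\times\R^2$ to $\R^m$. For almost every $s_0$, each zero $(s_0,w_0)$ lies on a smooth graph $(s,w(s))$ along which $F$ is flat at $s_0$.
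\end{lem}

\begin{proof}
We use a decomposition familiar from proofs of Sard's theorem. Build a countable family of submanifolds with coordinates, starting from the domain. Given a member $P$, add the regular zero sets of all partial derivatives, of order $\ge0$, of the components of $F|_P$, each covered by countably many coordinate patches. If $P$ has least dimension among the members through a given zero, then $F|_P$ is flat at that zero. Almost every $s_0$ is a regular value of $s$ on every member. For such $s_0$, take a local section of $s|_P$.
\end{proof}

\begin{lem}\label{lem:good}
For almost every level with finitely many closed orbits $\gamma_1,\dots,\gamma_n$, the following hold after translating that level to $s=0$.
\begin{enumerate}[(a)]
\item Near each $\gamma_i$ there are coordinates $(s,t,w)$, with $t\in\R/\Z$ and $w=x_1+ix_2$, in which $\gamma_i=\{s=0,w=0\}$ and
\[\Omega=dg\wedge dt+dx_1\wedge dx_2,\qquad g=A(s)-\pi\theta(s)|w|^2+Q+E,\qquad \partial_sg>0 .\]
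Here $A(0)=\int_{\gamma_i}\nu\neq0$. In the irrational case, $\theta(0)\notin\Q$ and $Q=0$. In the rational case, $\theta$ is a rational constant. With $\zeta=e^{-2\pi i\theta t}w$, we then have
\[Q=\kappa(s)\operatorname{Re}\zeta\operatorname{Im}\zeta\quad\text{(hyperbolic)},\qquad Q=\kappa(s)(\operatorname{Im}\zeta)^2\quad\text{(resonant)},\]
where $\kappa=0$ unless $2\theta\in\Z$. The remainder $E$ is $O(|w|^3)$. In the resonant case it may also have linear and quadratic terms, whose coefficients are flat at $s=0$.
\item There are $T>0$ and a set $B\subset I$ of outer density $1$ at $0$ such that, for $s\in B$, all closed orbits on level $s$ have minimal period at most $T$, and $\theta_i(s)\notin\Q$ for every irrational $\gamma_i$.
\end{enumerate}
\end{lem}

\begin{proof}
\textbf{Step 1: Cylinders.} Countably many smooth families $f_s$ of local return maps realize all closed orbits in the collar as fixed points. Close up the orbit segment from $w$ to $f_s(w)$ by a correction linear in $f_s(w)-w$. This gives a smooth family of loops $\Gamma(s,w)$. Apply Lemma~\ref{lem:flat} to the maps
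\[\Big(f_s(w)-w,\ \int_{\Gamma(s,w)}\nu\Big)\quad\text{and}\quad\big(f_s(w)-w,\ \operatorname{tr}Df_s(w)-2\cos2\pi\theta\big),\quad\theta\in\Q,\]
and discard the exceptional levels.

Along a graph on which $f_s(w)-w$ is flat at $0$, the loops sweep out a cylinder tangent to $X$ up to a flat error. It is symplectic near $s=0$, and the derivative of $\int_\Gamma\nu$ at $0$ is the period. So the first map has no zero on our level, which gives $\int_{\gamma_i}\nu\ne0$. The other maps place each resonant orbit on such a cylinder, with trace constant up to a flat error. Each remaining orbit is nondegenerate and lies on a true cylinder of closed orbits.

\medskip\noindent\textbf{Step 2: Coordinates.} Take action-angle coordinates $(\tau,t)$ for $H$ on the cylinder. Given a symplectic trivialization of the normal bundle, the symplectic neighborhood theorem extends them so that $\Omega=d\tau\wedge dt+dx_1\wedge dx_2$. Solving $H=s$ for $\tau$ defines $g$. Its linear part in $w$ vanishes and its quadratic part generates the linearized flow, both up to flat errors in the resonant case.

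By changing the trivialization, we can replace the quadratic part by any other whose time-one maps are conjugate to the given ones, smoothly in $s$. This gives the stated forms directly unless the eigenvalues are $\pm1$. In that case write the time-one map as $\pm(1+P_s)$, so that $\det P_s$ is flat. There is a smooth unit vector $e_s$ with $P_se_s$ flat. This is clear if $P_s$ is flat. Otherwise, divide $P_s$ by the largest possible power of $s$ and take the kernel of a row that is nonzero at $0$. In a symplectic basis starting with $e_s$, the matrix $1+P_s$ is a shear up to a flat error. This proves (a).

\medskip\noindent\textbf{Step 3: Density.} Countably many cylinders of closed orbits contain all nondegenerate closed orbits. Fix finitely many of them and an integer $T$. Let $B$ be the set of levels on which these cylinders give irrational orbits and all minimal periods are at most $T$. There are countably many such sets, and almost every point of each is a point of outer density $1$. This proves (b).
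\end{proof}

\subsection{Two propositions}
Fix a level as in Lemma~\ref{lem:good}, and write $w=re^{2\pi i\varphi}$. Choose disjoint closed \emph{tubes} $N_i=\{r\le r_0\}$. Shrink the collar and choose its product structure so that $t$ and $w$ are coordinates on $N_i\subset Y$ independent of $s$. By Theorem~\ref{thm:local}, or by hyperbolicity, we may assume that a rational $\gamma_i$ is the only full orbit of level $0$ in $N_i$.

Call $\gamma_i$ \emph{essential} if $c_i>0$ in some relation $\sum_j c_j[\gamma_j]=0$ in $H_1(Y;\Q)$ with all $c_j\ge0$. Adding such relations gives
\begin{equation}\label{eq:relation}
\sum_{i\text{ essential}}c_i[\gamma_i]=0,\qquad c_i>0 .
\end{equation}
Let $M$ be $Y$ with the interiors of the essential tubes removed. A class in $H_1(\partial N_i)$ has coordinates $(q,p)=(\oint dt,\oint d\varphi)$ and slope $p/q$. Put $v_i=(1,\theta_i(0))$. The kernel $\cL$ of $H_1(\partial M;\Q)\to H_1(M;\Q)$ is Lagrangian for the intersection form.

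\begin{prop}\label{prop:class}
There is $y\in H^1(M;\R)$ such that $y(v_i)\ge0$ for all essential $\gamma_i$, with strict inequality for the irrational ones.
\end{prop}

\begin{prop}\label{prop:pair}
There are exactly two essential orbits, say $\gamma_1$ and $\gamma_2$, and both are irrational. There are maps of annuli into $M$ that join $\partial N_1$ to $\partial N_2$, whose boundary classes are nonzero and have slopes arbitrarily close to $\theta_1(0)$ and $\theta_2(0)$. Every connected finite cover of $Y$ that is trivial over each essential tube has degree one.
\end{prop}

\subsection{Proof of Theorem~\ref{thm:two}}
We assume the two propositions, which are proved in \S\ref{sec:annuli}. The annuli realize infinitely many slopes, so the two-dimensional space $\cL$ projects onto both groups $H_1(\partial N_i;\Q)$. Hence both groups inject into $H_1(M;\Q)$, with the same image. Passing to the limit in the slopes gives $v_1=cv_2$ in $H_1(M;\R)$, and $c>0$ by Proposition~\ref{prop:class}. Thus $[\gamma_1]=c[\gamma_2]$ in $H_1(Y;\R)$. By \eqref{eq:relation}, both classes vanish.

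Write $M=M_1\#Y'$, where $M_1$ is the prime summand containing $\partial N_1$. By the previous paragraph, $M_1$ also contains $\partial N_2$ and has incompressible boundary, and $Y'$ is closed. Suppose $Y'\neq S^3$. By geometrization, $\pi_1(Y')$ is nontrivial and residually finite; see \cite{AFW15}. A nontrivial finite quotient gives a cover of $Y$ forbidden by Proposition~\ref{prop:pair}. So $M=M_1$ is irreducible.

By the enclosing theorem \cite{JS79}, the annuli can be homotoped into a Seifert piece of $M$ containing both boundary tori. If this piece is not $T^2\times[0,1]$, its base orbifold is hyperbolic. Freely homotopic curves on different boundary tori are then multiples of the fiber, which allows only one slope. Hence $M=T^2\times[0,1]$, and $\gamma_1,\gamma_2$ are the cores of a genus one Heegaard splitting of $Y$.

The group $H_1(Y;\Z)$ is generated by $\gamma_1$, so it is finite cyclic. The torsion of $H_1$ of a closed hypersurface in $\R^4$ has the form $G\oplus G$ \cite{Han38}. Therefore $H_1(Y;\Z)=0$, $Y=S^3$, and the cores form a Hopf link. Finally, every closed orbit in $S^3$ is essential, so there are no others.\qed

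\section{Existence of annuli}\label{sec:annuli}

Let $d$ be a large integer, and put $h=d^{-1/2}$ and $L=d^{4n+4}$. For each orbit choose a radius $\rho=\rho_i$. We take $\rho=L^{-4}$ in the resonant case, and any $\rho\le e^{-L^2}$ otherwise. Also choose a number $\tth_i\in\theta_i([-h,h])$. Implied constants do not depend on $d$, on $K$, or on these choices.

\subsection{Flat tubes}
Let $\psi:[0,\infty)\to[0,1]$ be smooth, equal to $0$ on $[0,2]$ and to $1$ on $[3,\infty)$. In each tube set
\[g^\flat=A(s)-\pi\theta(s)r^2+\psi(r/\rho)(Q+E)-2\pi(\theta(s)-\tth)\int_r^\infty\big(1-\psi(u/\rho)\big)u\,du ,\]
and replace $g$ by $g'=g+(1-\psi(|s|/h))(g^\flat-g)$. The difference $g'-g$ is supported in $\{r\le3\rho,\ |s|\le3h\}$. As $d\to\infty$, it tends to $0$ in $C^1$ and stays bounded in $C^2$.

From now on $\nu$ means $\nu+(g'-g)dt$, and $\Omega,\lambda,\omega,X$ are changed accordingly. By Moser's argument the new $\Omega$ is isotopic to the old one, so (F1) still applies. In the tubes, $\lambda$ is a positive multiple of $dt$ and $\xi$ is the $w$-plane, which we give its standard complex structure. The orbits, parameterized by $t$, solve $(\dot x_1,\dot x_2)=(\partial_2g',-\partial_1g')$. As $d,K\to\infty$, windows in $|s|\le2h$ converge to the original level $0$ in the sense of \S\ref{subsec:neck}.

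We only use levels with $|s|\le2h$. There, in the \emph{flat tube} $\{r\le2\rho\}$, the flow is the rigid rotation $\dot\varphi=\tth$. Hence the locally defined function $\zeta=e^{-2\pi i\tth t}w$ is $J_K$-holomorphic in the flat tube. Choose $f(r)$ equal to $0$ for $r\le\rho/2$ and to $1$ for $r\ge\rho$, with $f'>0$ in between. Put
\[\beta_i=f(r)(d\varphi-\tth_i\,dt).\]
The form $d\beta_i$ is pulled back from a non-negative form on the $\zeta$-plane, so it is non-negative on holomorphic curves. Also $\beta_i(X)=O(1)$ on $N_i$.

\begin{lem}\label{lem:orbits}
Let $s\in B\cap(-2h,2h)$. Let $\gamma$ be a closed orbit of the modified flow on level $s$, possibly multiply covered, of period at most $L$. As $d\to\infty$, it lies in the part $r=o(1)$ of some tube $N_i$. With $m=\oint_\gamma dt$, the following hold for large $d$.
\begin{enumerate}[(a)]
\item $\oint_\gamma\nu=m(A_i(0)+o(1))$.
\item If $\gamma_i$ is rational, then $\oint_\gamma\beta_i=0$.
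\item If $\gamma_i$ is irrational, then $\oint_\gamma\beta_i=m\cdot o(1)$. Unless $\gamma$ covers the core $\{r=0\}$, some fraction with denominator $m$ lies within $O(\rho)$ of the interval between $\tth_i$ and $\theta_i(s)$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose first that $\gamma$ misses all the sets $\{r\le3\rho\}$. Then it covers an orbit of the original flow of period at most $T$, so it is $o(1)$-close to some $\gamma_i$. This $\gamma_i$ is rational, because near an irrational orbit the only closed orbit of bounded period is the core.

Suppose next that $\gamma$ meets $\{r\le3\rho\}$ in $N_i$. Apply Gronwall's inequality to its excursions from this set, which follow the original flow for time $O(L)$. In the irrational case $\dot r=O(r^2)$, so $r\le4\rho$. In the hyperbolic case $r\le\rho e^{O(L)}$. In the resonant case, $\dot\zeta$ is a nilpotent linear term, plus $O(r^2)$, plus an error smaller than every power of $h$. Since $\rho=L^{-4}$ is a fixed power of $h$, we get $r=O(\rho L)=O(L^{-3})$. This proves the first assertion. Part (a) follows because $\nu$ differs from $g'dt+\frac12(x_1dx_2-x_2dx_1)$ by an exact form.

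Part (c) follows from the formula $\dot\varphi=\psi(r/\rho)\theta(s)+(1-\psi(r/\rho))\tth+O(\rho)$.

For (b), note that the flat tube is invariant and $\beta_i(X)=0$ there. So assume $r>2\rho$ along $\gamma$. The angle $\alpha=\arg\zeta$ satisfies
\[|\dot\alpha|\le O(|\sin\alpha|^k)+\epsilon ,\]
where $k=1$ in the hyperbolic case and $k=2$ in the resonant case. The first term is absent unless $2\theta\in\Z$, and $\epsilon=O(\max_\gamma r)$. Over a period, $\alpha$ changes by a multiple of $2\pi/q$, where $q$ is the denominator of $\theta$. A nonzero change takes time at least a constant times $\log(1/\epsilon)$ if $k=1$, and $\epsilon^{-1/2}$ if $k=2$. In the first situation above, these times tend to infinity while the minimal period is bounded. In the second, they are at least a constant times $L^2$ and $L^{3/2}$, while the period is at most $L$. So the change is zero.
\end{proof}

\subsection{Flux and anchors}
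The \emph{flux} of a piece of curve $\Sigma$ through the $i$-th tube is $\Phi_i(\Sigma)=\int_\Sigma d\beta_i\ge0$. Suppose that $\Sigma$ is compact, with boundary inside the essential tubes. Its projection to $Y$ defines a class in $H_2(M,\partial M)$. The boundary of that class is an element of $\cL$, which we call the \emph{trace} of $\Sigma$. Orient its components $(q_i,p_i)$ as boundaries of $\Sigma\cap N_i$. Stokes' theorem gives
\begin{equation}\label{eq:trace}
p_i-q_i\tth_i=\Phi_i(\Sigma)-\int_{\partial\Sigma\cap N_i}\beta_i .
\end{equation}

A slice circle inside a tube has positive \emph{degree} $\oint dt$. Suppose that, over some interval of levels, a proper curve stays in the interiors of the tubes. Then its total degree in $N_i$ is the same on all slices, and is positive exactly when the curve meets $N_i$ over that interval.

\begin{lem}\label{lem:anchor}
Fix a large $d$. Let $C_K$ be closed $J_K$-holomorphic curves of degree at most $d$, with $K\to\infty$. Let $S\subset B\cap(-2h,2h)$ satisfy $|S|\ge hd^{-4n-2}/8$. After passing to a subsequence, there are $s\in S$ and regular levels $\sigma_K\to s$ such that:
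\begin{enumerate}[(a)]
\item in the unit window about $\sigma_K$, the curve lies in the interiors of the essential tubes;
\item the circles of the slice at $\sigma_K$ converge uniformly, with bounded length, to finitely many closed orbits on level $s$, possibly multiply covered, of total period at most $7d/|S|$.
\end{enumerate}
\end{lem}

We call $\sigma_K$ an \emph{anchor} for $S$.

\begin{proof}
Let $\mu_K(s)$ be $K$ times the area of $C_K$ in the window of radius $3$ about $s$. Then $\int\mu_K\,ds\le6d$. By Fatou's lemma, there is $s\in S$ with $\mu_K(s)\le\mu:=7d/|S|$ along a subsequence. Note that $\mu=o(L)$. By \eqref{eq:compare}, the stretched area in this window is at most $\mu$ and the action tends to $0$.

By Lemma~\ref{lem:barrier}(c), the curves subconverge to $(-3,3)\times\Lambda$ with $\Lambda$ invariant. Pack small balls along the strip over an embedded orbit segment in $\Lambda$ and apply (F2). This shows that the segment has length $O(\mu)$. So $\Lambda$ consists of closed orbits of period at most $L$, and lies inside the tubes by Lemma~\ref{lem:orbits}. Every slice is null-homologous in $Y$, because $[C_K]$ is a multiple of $[\D]$ and $\D$ misses the collar. Hence only essential tubes have positive degree. This gives (a) for any level with $|a|<1$.

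Let $e$ be the unit tangent vector of the slices and $e^\xi$ its $\xi$-component. The coarea formula and the Cauchy--Schwarz inequality give
\[\int_{-1}^1da\int_{\text{slice}}\lambda\le\mu,\qquad \int_{-1}^1da\int_{\text{slice}}|e^\xi|\le(\mu\cdot\text{action})^{1/2}\to0 .\]
Choose a slice with $\int\lambda\le\mu$ and $\int|e^\xi|\to0$. It has boundedly many circles, since each has positive degree. The Arzel\`a--Ascoli theorem gives (b).
\end{proof}

\begin{lem}\label{lem:crossing}
There is $\hbar>0$ such that the following holds for large $d$ and $K$. Let $\Sigma$ be a compact connected piece of $C_K$ between two anchors, bounded by circles of the anchor slices that lie in rational tubes. If $\Sigma$ has area less than $\hbar$, then it lies in one rational tube.
\end{lem}

\begin{proof}
Let $N$ be the union of the rational tubes. By Lemma~\ref{lem:anchor}(a) and constancy of degree, the part of $\Sigma$ within $1/K$ of either anchor lies over $\operatorname{int}N$. Suppose that there are counterexamples with $d,K\to\infty$ and area tending to $0$. Center a unit window at the lowest level where $\Sigma$ leaves $\operatorname{int}N$. By Lemma~\ref{lem:barrier}(c), a subsequential limit is $(-1,1)\times\Lambda$, where $\Lambda$ is invariant under the original flow on level $0$. The lower half of the window shows that $\Lambda\subset N$, so $\Lambda$ is a union of orbits $\gamma_i$. The center shows that $\Lambda\not\subset\operatorname{int}N$. This is a contradiction.
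\end{proof}

\subsection{Proof of Proposition~\ref{prop:class}}
Fix a large $d$ and take $\tth_j=\theta_j(0)$ for all $j$. Let $\gamma_i$ be essential and irrational. Consider lines through a point of $N_i$ with $s=0$ and $r=3\rho/4$. Choose anchors for the two sets
\[S_-=B\cap(-2h,-h),\qquad S_+=B\cap(h,2h),\]
and let $\Sigma$ be the part of the line between them.

Each anchor circle bounds a disk in the line. The disk has area in $(0,1)$ and meets $\D$ at most once, so $|\oint\nu|\le1$. By Lemma~\ref{lem:orbits}(a), the degrees of the circles are bounded independently of $d$. By Lemma~\ref{lem:orbits}(c), the circles in irrational tubes therefore converge to the cores.

For large $K$, \eqref{eq:trace} now gives $p_j-q_j\theta_j(0)=\Phi_j(\Sigma)\ge0$ for irrational $\gamma_j$. The inequality is strict for $j=i$. Otherwise $\zeta$ would be locally constant on the line near the chosen point, and by unique continuation the line would meet an anchor at $r=3\rho/4$. For rational $\gamma_j$, the boundary term in \eqref{eq:trace} tends to $0$ by Lemma~\ref{lem:orbits}(b). The left side lies in a fixed discrete set, so it is non-negative for large $K$.

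With the appropriate sign, the class in $H^1(M)$ dual to $\Sigma$ takes the value $p_j-q_j\theta_j(0)$ on $v_j$. Let $y$ be the sum of these classes over $i$.\qed

\subsection{Main technical proposition}
An \emph{$\epsilon$-annulus} is a compact holomorphic annulus of area at most $d$ with the following properties.
\begin{itemize}
\item Its boundary circles lie in $\{\rho/2<r<\rho\}$ in two different essential irrational tubes. Their classes satisfy $0<|p-q\tth|\le\epsilon$.
\item It avoids $\{r<\rho/2\}$ in every essential irrational tube, and has zero flux through every essential rational tube.
\end{itemize}
We shall use the following observation for finitely many subspaces.
\begin{enumerate}
\item[$(*)$] Let $\gamma_i$ be irrational, and fix a subspace of $H_1(\partial N_i;\Q)$ of dimension at most one. For small $\epsilon$ and large $d$, it contains no integral class with $0<|p-q\tth_i|\le\epsilon$.
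\end{enumerate}

\begin{prop}\label{prop:count}
Let $\epsilon>0$. For large $d$, one can choose $\tth_i$, $\rho_i$, and finitely many levels and intervals $s_j\in G_j'\subset G_j\subset(-h,h)$, with $G'_j$ compact and $G_j$ open, such that the following holds for large $K$. Let $x_j\in Y$ be any points outside the parts $\{r<3\rho/2\}$ of the essential irrational tubes. Then for some $j$, the point $(s_j,x_j)$ lies on one of the following:
\begin{enumerate}[(a)]
\item an $\epsilon$-annulus in $G_j'\times Y$;
\item a subvariety of $G_j\times Y$ of area at most $d$, contained in $G_j\times N_i$ for an essential rational $\gamma_i$.
\end{enumerate}
\end{prop}

\subsection{Proof of Proposition~\ref{prop:pair}}
We first deduce Proposition~\ref{prop:pair} from Proposition~\ref{prop:count}. Let $\widehat Y\to Y$ be a connected finite cover, possibly the identity, that is trivial over each essential tube. In this proof, \emph{tube} means a lift of an essential tube. Let $\widehat\cL$ be the Lagrangian subspace associated to the complement of the tubes in $\widehat Y$.

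\medskip\noindent\textbf{Step 1: Pairs.}
Call two irrational tubes a \emph{pair} if the part of $\widehat\cL$ supported on their boundary tori projects onto the homology of each torus. Distinct pairs are disjoint. Indeed, if two pairs shared exactly one tube, then $\widehat\cL$ would contain two elements with nonzero intersection number.

An $\epsilon$-annulus lifts to $\widehat Y$ through any preimage of any of its points, because the cover is trivial over its boundary. A lift avoids $\{r<2\rho\}$ in every tube where it has no boundary. To see this, suppose that $r$ has a minimum less than $2\rho$ there. The function $\zeta$ is not locally constant near the minimum, since the annulus has no closed component. So the minimum is $0$. In an irrational tube this is excluded by definition, and in a rational tube it forces positive flux.

It follows from $(*)$ that, for small $\epsilon$ and large $d$, the two ends of any lift lie in a pair. Fix such $\epsilon$ and $d$, and a large $K$, as in Proposition~\ref{prop:count}.

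\medskip\noindent\textbf{Step 2: A closed cover.}
Let $Y_0$ be the complement in $\widehat Y$ of the parts $\{r<3\rho/2\}$ of the irrational tubes. It is connected. Fix $j$. We define families of subvarieties of area at most $d$.
\begin{itemize}
\item For a rational tube $N$, let $\mathcal F_N$ consist of the subvarieties of $G_j\times\widehat Y$ contained in $G_j\times N$.
\item For a pair $P$, remove from $G_j\times\widehat Y$ the parts $\{r\le\rho\}$ of its two tubes. Let $\mathcal F_P$ consist of the subvarieties of this open set that lie over $G'_j$ and avoid $\{r<2\rho\}$ in all other tubes.
\end{itemize}
Let $Z_N$ and $Z_P$ be the sets of $x\in Y_0$ such that $(s_j,x)$ lies on a member of the corresponding family. They are closed by (F3). For some $j$ they cover $Y_0$. Otherwise we could choose an uncovered point for every $j$, and the projections of these points would contradict Proposition~\ref{prop:count} and Step 1. Fix such a $j$.

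\medskip\noindent\textbf{Step 3: The sets are disjoint.}
This is clear for two rational tubes. Let $V\in\mathcal F_P$, and let $V'$ belong to a different family. Then $V\cap V'$ is compact. There is no common component, because it would be a closed curve. By (F3), it suffices to show that the intersection number vanishes.

If $V'\in\mathcal F_N$, contract it radially onto the core cylinder of $N$, which $V$ avoids. Throughout this homotopy, intersections stay in the compact set $G_j'\times N$. If $V'\in\mathcal F_{P'}$, translate it in $\R\times\widehat Y$ until it no longer meets the levels $G'_j$. Throughout this homotopy, intersections stay over $G_j'$ and outside $\{r<2\rho\}$ in all four tubes. In both cases the intersection number is zero.

\medskip\noindent\textbf{Step 4: Conclusion.}
Since $Y_0$ is connected, one of the sets equals $Y_0$. It is not $Z_N$, which lies in $N$. So $Z_P=Y_0$ for some pair $P$. Any other tube would contain points of $Y_0$ with $r<2\rho$, and $Z_P$ avoids such points. Hence $\widehat Y$ has exactly two tubes, both irrational.

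Applying this to the identity cover shows that $Y$ has exactly two essential orbits, both irrational. Applying it to a general cover then shows that the degree is one. Since there is no essential rational orbit, Proposition~\ref{prop:count} gives $\epsilon$-annuli for every $\epsilon$ and all large $d$. Project them to $Y$ and retract them radially into $M$.\qed

\subsection{Proof of Proposition~\ref{prop:count}}
We may assume that $\epsilon$ is small. In particular, it is less than the constant $\hbar$ of Lemma~\ref{lem:crossing}.

\medskip\noindent\textbf{Step 1: Choices.}
Put $D=d^{7/4}$. The fractions with denominator at most $D$ cut the range of $\theta_i$ on $(-h,h)$ into at most $d^4$ intervals. By Lemma~\ref{lem:good}(b), there is $B'\subset B\cap(-h,h)$ with $|B'|\ge hd^{-4n}/2$ such that, for every irrational $\gamma_i$, the set $\theta_i(B')$ lies in a compact interval containing no such fraction. Take $\tth_i\in\theta_i(B')$. For irrational $\gamma_i$, take $\rho_i$ so small that the second alternative of Lemma~\ref{lem:orbits}(c) cannot occur when $s\in B'$ and $m\le D$.

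Let $k=\lfloor d^2/2\rfloor$. Choose disjoint compact intervals $I_0<\dots<I_{3k}$ in $(-h,h)$ such that each set $S_l=B'\cap\operatorname{int}I_l$ has outer measure at least $hd^{-4n-2}/8$. For $1\le j\le k$, let $G_j$ be the open interval between $I_{3j-3}$ and $I_{3j}$. Let $G_j'$ be the convex hull of $I_{3j-2}\cup I_{3j-1}$, and let $s_j$ lie between these last two intervals.

Suppose that the conclusion fails for a sequence $K\to\infty$, with points $x_j$ depending on $K$. Let $C=C_K$ be a degree $d$ curve from (F1) through all the points $(s_j,x_j)$. Pass to a subsequence with anchors $\sigma_\pm$ for $S_\pm$ and $\sigma_l$ for $S_l$. Below, $K$ is large compared to $d$.

\medskip\noindent\textbf{Step 2: Bounds on flux and degree.}
Represent a class $z\in H^1(M;\R)$ by a closed form with constant coefficients near $\partial M$. Extend it over each essential tube by $z(1,\tth_i)\,dt+z(0,1)\beta_i$. The resulting form $\beta_z$ on $Y$ satisfies $\beta_z(X)=O(1)$, and $d\beta_z=z(0,1)\,d\beta_i$ in $N_i$.

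By \eqref{eq:relation}, there is a class $z$ whose values on the meridians are the numbers $c_i>0$. The limiting slices at $\sigma_\pm$ have total period $O(d/h)$. Stokes' theorem gives
\begin{equation}\label{eq:budget}
\Phi_i(C\cap\{\sigma_-\le s\le\sigma_+\})=O(d^{3/2})\qquad\text{for every essential }\gamma_i .
\end{equation}
Now let $y$ be the class from Proposition~\ref{prop:class}. By \eqref{eq:budget} and Stokes' theorem, the integral of $\beta_y$ over the slice at $\sigma_l$ is $O(d^{3/2})$. Apply Lemma~\ref{lem:orbits} to the limiting orbits. Those in rational tubes contribute non-negatively. Those in irrational tubes contribute at least a positive constant times their degree. So the total degree in the irrational tubes is $O(d^{3/2})$, which is less than $D$. By Step 1, in the irrational tubes the slice at $\sigma_l$ lies in $\{r<\rho/2\}$.

\medskip\noindent\textbf{Step 3: Cutting the curve.}
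In each essential irrational tube choose a regular value $\rho'\in(\rho/2,\rho)$ of $r$ on $C$. Between $\sigma_0$ and $\sigma_{3k}$, the curve meets $\{r=\rho'\}$ in circles disjoint from the anchor slices. Call them \emph{tube circles}, and orient them as the boundary of $C\cap\{r\le\rho'\}$. Because $\zeta$ is holomorphic, each has $p-q\tth>0$. By \eqref{eq:trace}, the sum of these numbers over the tube circles between two anchors is the flux between those anchors.

Cut $C$ along the tube circles, along the slices at $\sigma_0$ and $\sigma_{3k}$, and along those circles of the other slices $\sigma_l$ that lie in rational tubes. This produces three kinds of connected pieces:
\begin{itemize}
\item \emph{exterior} pieces, which lie outside $\sigma_0<s<\sigma_{3k}$;
\item \emph{inner} pieces, which lie between these levels in some $\{r\le\rho'\}$;
\item \emph{outer} pieces, which are the rest. Each lies between consecutive anchors.
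\end{itemize}
If an outer piece $\Sigma$ is bounded by $e$ tube circles and $b$ anchor circles, define its \emph{weight} by
\[\operatorname{wt}(\Sigma)=e-\chi(\Sigma)=2\operatorname{genus}(\Sigma)+2e+b-2 .\]

\medskip\noindent\textbf{Step 4: The total weight.}
A disk in $C$ bounded by an anchor circle either meets $\D$ or has area $|\oint\nu|$. The latter is at least $\frac12\min_i|A_i(0)|$, by Lemma~\ref{lem:orbits}(a). So only $O(d)$ pieces are such disks. These are the only outer pieces of negative weight. Together with at most $d$ spheres, they are also the only exterior pieces with $\chi>0$.

By Step 2, $O(d^{3/2})$ inner pieces reach $\sigma_0$ or $\sigma_{3k}$. Any other inner piece is bounded by tube circles alone. Since $dt$ is closed, their degrees $q$ sum to zero. So the sum of $p-q\tth$ over them is a positive integer. By \eqref{eq:budget}, there are $O(d^{3/2})$ inner pieces in all.

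An inner piece with $e$ tube circles has $\chi\le2-e$. Every tube circle bounds one inner piece and one outer piece. Adding Euler characteristics and using $\chi(C)\ge-d^2$, we obtain
\begin{equation}\label{eq:weight}
\sum_{\Sigma\text{ outer}}\operatorname{wt}(\Sigma)\le d^2+O(d^{3/2}).
\end{equation}
Call the part of $C$ between $\sigma_{3j-3}$ and $\sigma_{3j}$ the $j$-th \emph{block}. Call a block \emph{small} if its area and all its essential fluxes are at most $\epsilon$. All but $O(d^{3/2}/\epsilon)$ blocks are small. If every small block had total weight at least $3$, the left side of \eqref{eq:weight} would be at least $\frac32d^2-O(d^{3/2}/\epsilon)$. So for large $d$, some small block has total weight at most $2$. Fix its index $j$.

\medskip\noindent\textbf{Step 5: The pieces of a small block.}
Let $\Sigma$ be an outer piece of this block. If $e=0$, then $\Sigma$ lies in an essential rational tube by Lemma~\ref{lem:crossing}. It is not a disk, since its boundary circles have positive degree. So its weight is non-negative.

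Suppose that $e\ge1$. For an essential rational $\gamma_l$, \eqref{eq:trace} and Lemma~\ref{lem:orbits}(b) give $|p_l-q_l\theta_l|\le2\epsilon$. This number lies in a fixed discrete set, so it is zero. Thus the trace of $\Sigma$ on $\partial N_l$ is a multiple of $v_l$.

We claim that the tube circles of $\Sigma$ do not all lie in one tube $N_i$. Consider the elements of $\cL$ that are multiples of $v_l$ on the rational tori and vanish on the irrational tori other than $\partial N_i$. Since $\cL$ is isotropic, their components on $\partial N_i$ form a fixed subspace of dimension at most one. If the claim failed, the trace of $\Sigma$ would give an integral class in this subspace with $0<p-q\tth_i\le\epsilon$. This contradicts $(*)$.

Hence $\operatorname{wt}(\Sigma)\ge2$. If equality holds, then $\Sigma$ has genus zero, $e=2$ and $b=0$. Its fluxes through essential rational tubes then vanish by \eqref{eq:trace}, so it is an $\epsilon$-annulus.

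\medskip\noindent\textbf{Step 6: Conclusion.}
The block has weight at most $2$. So all its outer pieces lie in essential rational tubes, except for at most one $\epsilon$-annulus, which has no anchor circles. The outer pieces lying in a given rational tube therefore fit together along the anchors $\sigma_{3j-2}$ and $\sigma_{3j-1}$. Their union restricts to a subvariety of $G_j\times Y$.

The point $(s_j,x_j)$ lies on an outer piece between $\sigma_{3j-2}$ and $\sigma_{3j-1}$, and these levels belong to $G_j'$. So either (a) or (b) holds, contrary to our assumption.\qed

\appendix
\section{Resonant fixed points}\label{sec:local}

We prove Theorem~\ref{thm:local}. Passing to an iterate, we assume that $Df(0)$ is unipotent. We may also assume that $0$ is an isolated fixed point.

\subsection{Generating functions}
Fix a small $\epsilon>0$. After a linear conjugation and a dilation, $f$ is given on a large disk by a generating function $G$:
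\[f(x)-x=X_G\Big(\frac{x+f(x)}2\Big),\qquad X_G=(\partial_2G,-\partial_1G).\]
We can arrange that $G(0)=0$, that $0$ is the only critical point, and that the derivatives of $G$ of orders one to four have norm at most $\epsilon$.

Differentiating this relation gives the Hamilton--Jacobi equation: a family $G_t$ generates the isotopy of the Hamiltonian $H_t$ defined by
\begin{equation}\label{eq:HJ}
\partial_tG_t(z)=H_t\big(z+\tfrac12X_{G_t}(z)\big).
\end{equation}
For $G_t=tG$ we obtain an isotopy from the identity to $f$ with
\begin{equation}\label{eq:close}
|H_t-G|=O(|\nabla G|^2),\qquad |\nabla H_t-\nabla G|=O(\epsilon|\nabla G|).
\end{equation}
Extend $H_t$ periodically in $t$. Its trajectories $x(t)\ne0$ cross the gradient lines of $G$ transversely, always in the same direction.

Let $\eta^u$ be the flow of $\nabla G$. For $-1\le u\le0$, the Jacobian of $(t,u)\mapsto\eta^u(x(t))$ is comparable to $|\nabla G(x(t))|^2$. So for a trajectory segment near $0$,
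\begin{equation}\label{eq:area}
\int|\nabla G(x(t))|^2\,dt=O(1)\quad\text{if this map is injective.}
\end{equation}
Also, $|\nabla G|$ decays no faster than $e^{-\epsilon|u|}$ along gradient lines. Hence
\begin{equation}\label{eq:gradient}
|\nabla G(x)|^2\le2\epsilon|G(x)|
\end{equation}
whenever the gradient line through $x$ tends to $0$ in one direction.

\subsection{An almost conserved energy}

\begin{lem}\label{lem:energy}
There is a function $W$ near $0$ such that, with $v=f(x)-x$,
\[|W(x)-G(x)|\le c_1|v|^2,\qquad |W(f(x))-W(x)|\le c_2|v|^4 ,\]
where $c_1$ is independent of $\epsilon$.
\end{lem}

\begin{proof}
Let $P$ be a polynomial of degree at most three with small non-constant coefficients. Let $x_\tau(z)$ be the final point of the trajectory of $X_P$ of duration $\tau$ whose endpoints have midpoint $z$. By \eqref{eq:HJ}, the time-one map of $P$ is generated by
\[G_P(z)=\int_0^1P(x_\tau(z))\,d\tau .\]
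This construction commutes with translations, with adding constants, and with the rescalings $P\mapsto\delta^{-2}P(\delta\,\cdot)$. Let $\Psi(P)$ be the third-order Taylor polynomial of $G_P$ at $0$. The map $\Psi$ is smooth, $\Psi(0)=0$, and $D\Psi(0)$ is the identity. So $\Psi$ is a bi-Lipschitz diffeomorphism between neighborhoods of the constant polynomials.

Given $x\ne0$, let $z$ be the midpoint of $x$ and $f(x)$. Use $\Psi^{-1}$ to choose $P=P_x$ such that $G_P$ agrees with $G$ to third order at $z$. The derivatives of $P$ are $O(\epsilon)$, and its time-one map sends $x$ to $f(x)$. Thus $P(x)=P(f(x))$, and $|\nabla P|=O(|v|)$ within distance $O(|v|)$ of $x$. Define $W(x)=P_x(x)$ and $W(0)=0$. The first estimate holds because $G(z)$ is an average of values of $P$ within distance $O(|v|)$ of $x$.

Let $P'=P_{f(x)}$ and $\delta=|v|/\epsilon\le1$. The function $G_{P'}$ agrees with $G$ to third order at a point within $2|v|$ of $z$. So for $m\le3$, the $m$-th derivatives of $G_P-G_{P'}$ at $z$ are $O(\delta^{4-m})$. Rescale by $\delta$ about $z$. The rescaled $P$ and $P'$ have non-constant coefficients $O(\epsilon)$, and their images under $\Psi$ differ by $O(\delta^2)$. Hence they differ by $O(\delta^2)$ themselves. Undoing the rescaling gives $|P-P'|=O(\delta^4)$ within distance $\delta$ of $z$. Evaluating at $f(x)$ gives the second estimate.
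\end{proof}

Consider a trajectory segment close to $0$, between integer times $t_0<t_1$, along which \eqref{eq:gradient} holds. For small $\epsilon$, Lemma~\ref{lem:energy} gives $|W-G|\le|G|/2$ along it. It also shows that $\log|W|$ changes by $O(|\nabla G|^2)$ in each unit of time. Therefore
\begin{equation}\label{eq:drift}
\Big|\log\Big|\frac{G(x(t_1))}{G(x(t_0))}\Big|\Big|\le c_3+c_3\int_{t_0}^{t_1}|\nabla G(x(t))|^2\,dt .
\end{equation}

\subsection{Proof of Theorem~\ref{thm:local}}

\noindent\textbf{Case 1: $0$ is not a local extremum of $G$.}
Suppose that a full trajectory $x(t)\neq0$ stays in a small disk about $0$. We claim that the map in \eqref{eq:area} is injective on $\R\times[-1,0]$. Otherwise, sliding a trajectory segment along the gradient lines produces a closed transversal to $\nabla G$. It contains a simple closed transversal. Then $G$ has an extremum in the interior of the disk that this curve bounds. The extremum must be at $0$, contrary to our assumption.

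By \eqref{eq:area}, $x(t)\to0$ as $t\to\pm\infty$. So the trajectory together with $0$ is a Jordan curve. Along the trajectory, one of $\pm\nabla G$ always points into the bounded region. The corresponding gradient lines stay in that region and tend to $0$. Thus \eqref{eq:gradient} holds along the trajectory. Now \eqref{eq:area} and \eqref{eq:drift} show that $G(x(t))$ does not tend to $0$, a contradiction. So the second alternative of the theorem holds.

\medskip\noindent\textbf{Case 2: $0$ is a local extremum of $G$.}
Replacing $f$ by $f^{-1}$ if necessary, assume that it is a minimum. For small $c>0$, the component $\Delta$ of $\{G\le c\}$ containing $0$ is a disk filled by gradient lines issuing from $0$. So \eqref{eq:gradient} holds on $\Delta$. Let $\psi$ be a cutoff function equal to $1$ on $[0,1/2]$ and to $0$ near $1$, and put
\[\widetilde H_t=G+\psi(G/c)(H_t-G).\]
By \eqref{eq:gradient}, $\widetilde H_t$ also satisfies \eqref{eq:close}. Its time-one map preserves $\Delta$ and agrees with $f$ near $0$. Its rotation number is zero at $0$, because $Df(0)$ is unipotent, and is nonzero on $\partial\Delta$.

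Blow up $0$ and apply the Poincar\'e--Birkhoff theorem. For every large integer $q$, we obtain a closed trajectory of period $q$ that winds once around $0$. It crosses each gradient line exactly once, so \eqref{eq:area} holds over one period. Outside any neighborhood of $0$, the rate at which trajectories cross the gradient lines is bounded below. So these closed trajectories come arbitrarily close to $0$ as $q\to\infty$.

While such a trajectory remains in $\{G\le c/2\}$, it is a trajectory of $H_t$, and by \eqref{eq:drift} the value of $G$ can grow by at most a fixed factor. Hence the whole trajectory tends to $0$ as $q\to\infty$. These trajectories give periodic orbits of $f$ in every neighborhood of $0$, which is the first alternative.\qed

\begin{thebibliography}{CGHHL23b}

\bibitem[AFW15]{AFW15} M. Aschenbrenner, S. Friedl, H. Wilton. \emph{3-manifold groups}. EMS Series of Lectures in Mathematics, 2015.

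\bibitem[BG94]{BG94} G. Benettin, A. Giorgilli. On the Hamiltonian interpolation of near-to-the-identity symplectic mappings with application to symplectic integration algorithms. \emph{J. Stat. Phys.} 74 (1994).

\bibitem[Bon69]{Bon69} J.-M. Bony. Principe du maximum, in\'egalit\'e de Harnack et unicit\'e du probl\`eme de Cauchy pour les op\'erateurs elliptiques d\'eg\'en\'er\'es. \emph{Ann. Inst. Fourier} 19 (1969).

\bibitem[CDR23]{CDR23} V. Colin, P. Dehornoy, A. Rechtman. On the existence of supporting broken book decompositions for contact forms in dimension 3. \emph{Invent. Math.} 231 (2023).

\bibitem[CGHHL23a]{CGHHL23a} D. Cristofaro-Gardiner, U. Hryniewicz, M. Hutchings, H. Liu. Contact three-manifolds with exactly two simple Reeb orbits. \emph{Geom. Topol.} 27 (2023).

\bibitem[CGHHL23b]{CGHHL23b} D. Cristofaro-Gardiner, U. Hryniewicz, M. Hutchings, H. Liu. Proof of Hofer--Wysocki--Zehnder's two or infinity conjecture. arXiv:2310.07636.

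\bibitem[CGHP19]{CGHP19} D. Cristofaro-Gardiner, M. Hutchings, D. Pomerleano. Torsion contact forms in three dimensions have two or infinitely many Reeb orbits. \emph{Geom. Topol.} 23 (2019).

\bibitem[CGP24]{CGP24} D. Cristofaro-Gardiner, R. Prasad. Low-action holomorphic curves and invariant sets. arXiv:2401.14445.

\bibitem[FH22]{FH22} J. Fish, H. Hofer. Almost existence from the feral perspective and some questions. \emph{Ergodic Theory Dynam. Systems} 42 (2022).

\bibitem[FH23]{FH23} J. Fish, H. Hofer. Feral curves and minimal sets. \emph{Ann. of Math.} 197 (2023).

\bibitem[GG18]{GG18} V. Ginzburg, B. G\"urel. Hamiltonian pseudo-rotations of projective spaces. \emph{Invent. Math.} 214 (2018).

\bibitem[Gro85]{Gro85} M. Gromov. Pseudo holomorphic curves in symplectic manifolds. \emph{Invent. Math.} 82 (1985).

\bibitem[Han38]{Han38} W. Hantzsche. Einlagerung von Mannigfaltigkeiten in euklidische R\"aume. \emph{Math. Z.} 43 (1938).

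\bibitem[Hut16]{Hut16} M. Hutchings. Mean action and the Calabi invariant. \emph{J. Mod. Dyn.} 10 (2016).

\bibitem[HWZ98]{HWZ98} H. Hofer, K. Wysocki, E. Zehnder. The dynamics on three-dimensional strictly convex energy surfaces. \emph{Ann. of Math.} 148 (1998).

\bibitem[HWZ03]{HWZ03} H. Hofer, K. Wysocki, E. Zehnder. Finite energy foliations of tight three-spheres and Hamiltonian dynamics. \emph{Ann. of Math.} 157 (2003).

\bibitem[HZ87]{HZ87} H. Hofer, E. Zehnder. Periodic solutions on hypersurfaces and a result by C. Viterbo. \emph{Invent. Math.} 90 (1987).

\bibitem[JS79]{JS79} W. Jaco, P. Shalen. Seifert fibered spaces in 3-manifolds. \emph{Mem. Amer. Math. Soc.} 21 (1979), no. 220.

\bibitem[LCY97]{LCY97} P. Le Calvez, J.-C. Yoccoz. Un th\'eor\`eme d'indice pour les hom\'eomorphismes du plan au voisinage d'un point fixe. \emph{Ann. of Math.} 146 (1997).

\bibitem[McD91]{McD91} D. McDuff. The local behaviour of holomorphic curves in almost complex 4-manifolds. \emph{J. Differential Geom.} 34 (1991).

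\bibitem[Pra24]{Pra24} R. Prasad. High-dimensional families of holomorphic curves and three-dimensional energy surfaces. arXiv:2405.01106.

\bibitem[Sik94]{Sik94} J.-C. Sikorav. Some properties of holomorphic curves in almost complex manifolds. In \emph{Holomorphic curves in symplectic geometry}, Progr. Math. 117, Birkh\"auser, 1994.

\bibitem[Str90]{Str90} M. Struwe. Existence of periodic solutions of Hamiltonian systems on almost every energy surface. \emph{Bol. Soc. Brasil. Mat.} 20 (1990).

\bibitem[Tau98]{Tau98} C. Taubes. The structure of pseudo-holomorphic subvarieties for a degenerate almost complex structure and symplectic form on $S^1\times B^3$. \emph{Geom. Topol.} 2 (1998).

\bibitem[Yan16]{Yan16} J. Yan. Existence of periodic points near an isolated fixed point with Lefschetz index one and zero rotation for area preserving surface homeomorphisms. \emph{Ergodic Theory Dynam. Systems} 36 (2016).

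\end{thebibliography}
\end{document}
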